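\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\def\HH{{\mathbb H}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\e{\mathrm{e}}
\def\i{\mathrm{i}}
\def\one{\mathbf{1}}
\def\cP{{\mathcal P}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\PSL{\operatorname{PSL}}
\def\dist{\operatorname{dist}}
\def\spec{\operatorname{spec}}
\def\hgt{\operatorname{ht}}

\begin{document}

\title[Periodic point scatterers on the hyperbolic plane]{Absolutely continuous spectrum for periodic point scatterers and potentials on the hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Laplacian on the hyperbolic plane with a point scatterer at each point of an orbit of a cofinite Fuchsian group, or with a bounded potential invariant under the group. We prove that above some energy the spectrum is purely absolutely continuous. At weak coupling this holds above any prescribed energy larger than $1/4$. We also show that there are no gaps in this range, assuming that the potential decays in any cusps. In particular the Bethe--Sommerfeld conjecture holds on the hyperbolic plane for every cocompact group.
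\end{abstract}

\maketitle

\section{Introduction}

Point scatterers on hyperbolic surfaces go back to the pseudo-Laplacians of Colin de Verdi\`ere \cite{CdV}. Uebersch\"ar proved an exact trace formula for them, on compact surfaces \cite{U1} and on surfaces with one cusp \cite{U2}. His formula is a sum over diffractive orbits, which describe multiple scattering by the lifts of the scatterer to the hyperbolic plane. These lifts form an infinite periodic array, a hyperbolic Kronig--Penney crystal. The present paper is about the spectrum of this crystal.

Two facts are fundamental for crystals in Euclidean space. The spectrum is purely absolutely continuous, by a theorem of Thomas \cite{Th}. In dimension at least two it has only finitely many gaps. This is the Bethe--Sommerfeld conjecture, proved in the plane in \cite{PS,DT} and in all dimensions, for smooth potentials, by Parnovski \cite{Pa}. Periodic point scatterers in Euclidean space are treated in \cite{Al}. All of this rests on the Floquet--Bloch decomposition, which has no finite-dimensional counterpart for a Fuchsian group. Hippi, Lequen, Mikkelsen, Sahlsten and Uebersch\"ar \cite{HLMSU} recently pointed out that absolute continuity on the hyperbolic plane is largely open, even for small bumps placed along an orbit.

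We prove both properties at high energy, for an arbitrary coupling constant and for an arbitrary bounded periodic potential. No smoothness, arithmeticity or genericity is assumed.

The idea is as follows. An energy identity shows that a real approximate eigenfunction looks, at most places, like a standing horocyclic wave $y^{1/2}\cos(k\log y+\phi)$. Its translate by an element of the group is another approximate eigenfunction, with phase shifted by $2k\log|cx+d|$. This shift is not constant, so the two waves have a non-zero mutual flux towards infinity. By Green's formula the flux is controlled by the error in the eigenvalue equation. Hence an approximate eigenfunction cannot be concentrated in a horocyclic strip, and this excludes both singular spectrum and edges of gaps. The energy identity is of the type introduced by Kato \cite{Ka} and Morawetz \cite{Mo}. The use of the non-linearity of M\"obius maps is in the spirit of Dolgopyat's method \cite{Do}.

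\section{Background and Results}

\subsection{The hyperbolic plane}
Let $\HH=\{x+\i y: y>0\}$, with area $d\mu=y^{-2}dx\,dy$ and Laplacian $\Delta=y^2(\partial_x^2+\partial_y^2)$. We write $\|\cdot\|$ for the norm of $L^2(\HH,\mu)$, $\|\cdot\|_Q$ for the norm of $L^2(Q,\mu)$, and $H^2$ for the domain of $\Delta$. Gradients are hyperbolic. Throughout,
$$t=-\log y,\qquad E=\tfrac14+k^2,\quad k>0 .$$

Let $\Gamma\subset\PSL(2,\RR)$ be a discrete group such that $X=\Gamma\backslash\HH$ has finite area. For a parabolic fixed point $p$, let $\hgt_p(z)$ be the imaginary part of $z$ in a coordinate in which the stabiliser of $p$ acts by integer translations. Fix $Y\geq1$ such that the horoballs $\{\hgt_p>Y\}$ are disjoint (cf.\ \cite{Iw}, Chapter 2). Define the \emph{depth} $D$ to be $\log(\hgt_p/Y)$ on each of these horoballs and $0$ elsewhere. It is $\Gamma$-invariant and $1$-Lipschitz, and $\{D=0\}$ is compact modulo $\Gamma$. If $X$ is compact, then $D=0$.

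For $\Re s\geq\frac12$ the fundamental solution of $-\Delta-s(1-s)$, as a function of the distance $r$, is (cf.\ \cite{Er}, Chapter 3)
\begin{equation}\label{green}
G_s(r)=\frac{1}{2\pi}Q_{s-1}(\cosh r)=\frac{\Gamma(s)\,\e^{-sr}}{2\sqrt\pi\,\Gamma(s+\frac12)}\;{}_2F_1(\tfrac12,s;s+\tfrac12;\e^{-2r}),
\end{equation}
where $\Gamma(s)$ is the Gamma function. As $r\to0$,
\begin{equation}\label{greenzero}
G_s(r)=-\frac{\log r}{2\pi}+b(s)+o(1),\qquad 2\pi b(s)=\log2+\frac{\Gamma'}{\Gamma}(1)-\frac{\Gamma'}{\Gamma}(s).
\end{equation}

\subsection{Definition of the operators}
For a bounded, measurable, real and $\Gamma$-invariant function $V$ we put $H_V=-\Delta+V$, with domain $H^2$.

Next let $z_0\in\HH$ and $\cP=\Gamma z_0$. Choose $0<r_0\leq\frac12$ such that the balls $B_p=B(p,r_0)$, $p\in\cP$, are disjoint. Fix a smooth real function $\chi$ with $\chi(r)=1$ for $r\leq r_0/2$ and $\chi(r)=0$ for $r\geq r_0$. For $\Re s\geq\frac12$ with $s(1-s)$ real, let $\Psi_p=\chi(r)\Re G_s(r)$, where $r=\dist(\cdot,p)$.

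Let $\beta\in(\RR\cup\{\infty\})\setminus\{0\}$. The \emph{periodic point scatterer} $H_\beta$ acts as $-\Delta$ away from $\cP$. Its domain consists of the functions
\begin{equation}\label{domain}
u=v+\sum_{p\in\cP}c_p\Psi_p,\qquad v\in H^2,\quad c\in\ell^2(\cP),
\end{equation}
which satisfy at each $p\in\cP$ the boundary condition
\begin{equation}\label{bc}
u=c_p\Big(-\frac{\log r}{2\pi}+\frac1\beta\Big)+o(1),\qquad r\to0 .
\end{equation}
The domain does not depend on $s$, since changing $s$ changes $\Psi_p$ by a compactly supported function in $H^2$.

The operator $H_\beta$ is symmetric by Green's formula. For large real $s$, the equation $(H_\beta-s(1-s))u=f$ is solved by $u=u_0+\sum c_pG_s(\dist(\cdot,p))$, where $u_0=(-\Delta-s(1-s))^{-1}f$ and
\begin{equation}\label{matrix}
\Big(\frac1\beta-b(s)\Big)c_p-\sum_{p'\neq p}G_s(\dist(p,p'))\,c_{p'}=u_0(p).
\end{equation}
This system is diagonally dominant for large $s$. Hence $H_\beta$ is self-adjoint, and $\|v\|_{H^2}+\|c\|_{\ell^2}\ll\|H_\beta u\|+\|u\|$. Up to the normalisation of the coupling constant, the row sum of the matrix in \eqref{matrix} is the spectral function of \cite{U2}. On $\Gamma$-invariant functions, \eqref{bc} defines the point scatterer on $X$.

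\subsection{The spectrum}
For cocompact groups, $C^*$-algebraic methods show that the spectrum is a locally finite union of intervals, possibly degenerate. See Br\"uning and Sunada \cite{BS} for elliptic operators and Br\"uning and Geyler \cite{BG} for point scatterers. Marcolli and Mathai \cite{MM} discuss the relation to the Bethe--Sommerfeld conjecture. These methods give no information on the spectral type, and they allow infinitely many gaps.

Periodic operators on trees have no singular continuous spectrum, because their Green's functions are algebraic \cite{ABS}; see also \cite{KLW}. For weak random potentials, absolutely continuous spectrum is known on trees \cite{Kl,AW}, and Becker and Oltman \cite{BO} recently obtained it on the hyperbolic square lattice. We know of no earlier result of this kind for a non-constant periodic potential on $\HH$.

\subsection{Results}
Let $H$ denote either $H_V$ or $H_\beta$.

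\begin{thm}\label{main}
There is $E_0>\frac14$ with the following properties.
\begin{itemize}
\item[(i)] The spectrum of $H$ in $(E_0,\infty)$ is purely absolutely continuous.
\item[(ii)] $(E_0,\infty)\subset\spec H$. If $H=H_V$ and $X$ has cusps, we assume here that $V$ tends to zero in the cusps.
\end{itemize}
For $H_V$ one can take $E_0=C_\Gamma M^2\log^2M$, where $M=2+\|V\|_\infty$. Moreover, any prescribed $E_0>\frac14$ is admissible if $\|V\|_\infty$, respectively $\beta>0$, is small enough in terms of $\Gamma$, $z_0$ and $E_0$.
\end{thm}

Theorem \ref{main} will follow from a bound on the spectral projections $\one_I(H)$. For $t_1\in\RR$ put
$$\rho=\exp(-|t-t_1|-4D).$$

\begin{thm}\label{smooth}
With $E_0$ as in Theorem \ref{main}, there is a constant $C$, independent of $t_1$, such that
$$\|\rho^{1/2}\one_I(H)\|^2\leq C\,\frac{\log(2+k)}{k}\,|I|$$
for every interval $I\subset(E_0,\infty)$ of length at most $1$ which contains $\frac14+k^2$.
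\end{thm}

By Kato's theory of smooth operators (\cite{RS}, Theorem XIII.25), Theorem \ref{smooth} implies the local decay estimate
$$\int_{-\infty}^\infty\|\rho^{1/2}\e^{-\i\theta H}\one_{(E_0,\infty)}(H)\psi\|^2\,d\theta\ll\|\psi\|^2 .$$
We make no claim about energies below $E_0$. In particular the full analogue of Thomas's theorem remains open.

\section{The effective potential}

We first put the two kinds of perturbation into a common form. For $0<\delta<\frac1{10}$ and $k>0$ define
\begin{equation}\label{param}
h=\frac{\delta}{1+k},\qquad L=\log\frac1h,\qquad\eta=\frac\delta L,\qquad\kappa=\delta\eta .
\end{equation}
Note that $L>1$ and $h^2\leq\eta\leq\delta$.

\begin{defn}
A bounded self-adjoint operator $V$ on $L^2(\HH)$ is \emph{$(\delta,k)$-weak} if
\begin{itemize}
\item[(i)] it preserves real functions, commutes with $\Gamma$, and $\|V\|\leq\delta k$;
\item[(ii)] there is a countable partition of $\HH$ into measurable \emph{cells} $Q$ of diameter at most $1$, such that $V\one_Q=\one_QV$ and
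\begin{equation}\label{weak}
\|Vu\|_Q^2\leq\kappa^2k^2\|u\|_Q^2+\kappa\|y\,\partial_xu\|_Q^2,\qquad u\in H^2 .
\end{equation}
\end{itemize}
\end{defn}

Multiplication by a real $\Gamma$-invariant function is $(\delta,k)$-weak as soon as $\|V\|_\infty\leq\kappa k$. At a given energy, a point scatterer can be replaced by a separable potential.

\begin{lem}\label{effective}
Fix $\delta$, $k_0>0$ and $\beta$. There is $k_1\geq k_0$ such that for each $k\geq k_1$ there is a $(\delta,k)$-weak operator $V$ with the following property. To each real $u$ in the domain of $H_\beta$ corresponds a real $v\in H^2$ such that, with $F=(H_\beta-E)u$,
\begin{equation}\label{compare}
\|(-\Delta+V-E)v\|\leq2\|F\|,\qquad\|u-v\|_Q\leq\tfrac12\|v\|_Q+k^{-1}\|F\|_Q
\end{equation}
for all cells $Q$. If $\beta>0$ is small enough, we may take $k_1=k_0$.
\end{lem}

\begin{proof}
Implied constants may depend on $k_0$ and $\chi$. Take $s=\frac12+\i k$ in \eqref{domain}, and write
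$$(-\Delta-E)\Psi_p=\delta_p-\Phi_p,\qquad\Phi_p=[\Delta,\chi]\Re G_s .$$
The Taylor coefficients of the hypergeometric series in \eqref{green} are dominated by those of $(1-z)^{-1/2}$, and the quotient of Gamma functions is $O(k^{-1/2})$. Thus $|G_s(r)|\ll(kr)^{-1/2}$ for $r\leq1$, and
\begin{equation}\label{Phi}
\Phi_p=k^{1/2}\Re\big(\e^{-\i kr}\phi_k(r)\big),
\end{equation}
where $\phi_k$ is supported in $[r_0/2,r_0]$ and is bounded in $C^1$, uniformly in $k\geq k_0$. In particular $\|\Psi_p\|\ll k^{-1/2}$ and $\|\Phi_p\|\ll k^{1/2}$.

Let $v$ and $c_p$ be as in \eqref{domain}. Then $F=(-\Delta-E)v-\sum c_p\Phi_p$, and \eqref{bc} reads $v(p)=(\beta^{-1}-\Re b(s))c_p$. Pairing $F$ with $\Psi_p$ gives
$$c_p=\lambda\big(\langle v,\Phi_p\rangle+\langle F,\Psi_p\rangle\big),$$
where, by \eqref{greenzero} and Stirling's formula,
$$\frac1\lambda=\frac1\beta-\Re b(s)-\langle\Phi_p,\Psi_p\rangle=\frac1\beta+\frac{\log k}{2\pi}+O(1).$$
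Put $V=-\lambda\sum_p\langle\cdot,\Phi_p\rangle\Phi_p$. As cells we take the balls $B_p$ and any partition of their complement into sets of diameter at most $1$. We have $\|V\|\ll|\lambda|k$ and
$$(-\Delta+V-E)v=F+\lambda\sum_p\langle F,\Psi_p\rangle\Phi_p .$$
So \eqref{compare} and $\|V\|\leq\delta k$ hold once $|\lambda|$ is small.

It remains to check \eqref{weak}. On the annulus $r_0/2\leq r\leq r_0$, the function $y\,\partial_xr$ vanishes only on the vertical line through $p$. Given $\epsilon>0$, split $\Phi_p$ smoothly into a piece supported near this line, in a set of area $\epsilon$, and a remainder. Apply the Cauchy--Schwarz inequality to the first piece. In the second, use \eqref{Phi} and integrate by parts in $x$. We obtain
$$|\langle f,\Phi_p\rangle|^2\ll\epsilon k\|f\|_{B_p}^2+C_\epsilon k^{-1}\big(\|f\|_{B_p}^2+\|y\partial_xf\|_{B_p}^2\big),\qquad f\in H^2 .$$
The constants do not depend on $p$, because $y\partial_x$ is invariant under $z\mapsto x_0+\ell z$. Therefore
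$$\|Vf\|_{B_p}^2\ll\lambda^2(\epsilon k^2+C_\epsilon)\|f\|_{B_p}^2+\lambda^2C_\epsilon\|y\partial_xf\|_{B_p}^2 .$$
For large $k$ we have $|\lambda|\ll1/\log k$ and $\kappa\geq\delta^2/(2\log k)$. Taking first $\epsilon$ small and then $k$ large proves \eqref{weak}.

The resulting threshold for $k$ can be taken to be the same for all $\beta>0$. Below that threshold, $\lambda\to0$ uniformly as $\beta\to0$, so that $\|V\|\leq\kappa k$ for small $\beta$. This proves the last assertion.
\end{proof}

\section{Horocyclic waves}

In this section and the next we fix $k_0>0$, $k\geq k_0$, a $(\delta,k)$-weak operator $V$ and a real $u\in H^2$. We put
$$F=(-\Delta+V-E)u .$$
Implied constants depend only on $\Gamma$ and $k_0$; in particular they do not depend on $\delta$. We assume that $\delta$ is small in terms of $\Gamma$ and $k_0$.

\subsection{Notation}
Integrals written without a measure are taken with respect to $dx\,dt=y\,d\mu$. Put
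$$w=y^{-1/2}u,\qquad\sigma=y^{-1/2}(-\Delta-E)u=y^{-1/2}(F-Vu).$$
Then $\int w^2=\|u\|^2$, and
\begin{equation}\label{ode}
w_{tt}+y^2w_{xx}+k^2w=-\sigma .
\end{equation}
We introduce the complex amplitude $q$ and three densities,
$$q=w_t+\i kw,\qquad n=|q|^2,\qquad\tau=y^2w_x^2,\qquad m=\tau+\eta n+\eta^{-1}\sigma^2 .$$
Note that $w^2+y^{-1}|\nabla u|^2\ll n+\tau$. A standing horocyclic wave is a function for which $q=A\e^{\i kt}$ with a constant $A\in\CC$.

We use the weights
$$W_0=\exp(-\eta|t-t_1|-4\eta D),\qquad W(z)=W_0(z^*),\quad\text{where } z^*=x+\i y/h .$$
The function $\log W_0$ is $5\eta$-Lipschitz, and $\eta L=\delta$. Hence
\begin{equation}\label{slow}
W_0(z)\asymp W_0(z')\quad\text{if }\dist(z,z')\ll L .
\end{equation}
In particular $W\asymp W_0\geq\rho$. We put
$$N=\int Wn,\qquad T=\int W\tau .$$

Let $g$ range over the affine maps $g(z)=x_0+\ell z$, $\ell>0$, with the measure $dg=\ell^{-2}dx_0\,d\ell$. Thus $g\mapsto g(\i)$ carries $dg$ to $d\mu$. A subscript $g$ indicates a quantity formed from $u\circ g$ in place of $u$. We have $\int_Sn_g=\int_{gS}n$, and similarly for $\tau$ and $m$. For fixed $z$, the map $g\mapsto g^{-1}z$ carries $dg$ to $dx\,dt$. So if $S$ lies within distance $O(L)$ of $\i$, Fubini's theorem and \eqref{slow} give
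\begin{equation}\label{fubini}
\int W_0(g(\i))\Big(\int_Sm_g\Big)dg\ll\Big(\int_S1\Big)\int Wm .
\end{equation}

\subsection{The energy identity}
Call a point $x+\i y$ \emph{descending} if it lies in one of the horoballs $\{\hgt_p>Y\}$, and either $p=\infty$ or $|x-p|\geq2y$. For finite $p$, the function $\hgt_p$ is a multiple of $y/|z-p|^2$. It follows that $\partial_tD\leq-\frac35$ at descending points. Let $N_+$ be the integral of $Wn$ over the points $z$ for which $z^*$ is not descending. If $X$ is compact, then $N_+=N$.

\begin{lem}\label{energy}
If $\|F\|^2\leq\kappa^2N$, then $N\leq12N_+$ and $\int Wm\ll\eta N$.
\end{lem}

\begin{proof}
Multiplying \eqref{ode} by $2w_t$ gives
$$\partial_t(n-\tau)+\partial_x(2y^2w_xw_t)-2\tau=-2\sigma w_t .$$
We integrate this against $W$ and obtain
\begin{equation}\label{morawetz}
\int W_t\,n+2T=\int W_t\,\tau-2\int y^2W_xw_xw_t+2\int W\sigma w_t .
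\end{equation}
This is clear for $u\in C_c^\infty(\HH)$, and extends to $H^2$ by density.

We have $|W_t|\leq5\eta W$ and $|yW_x|\leq4\eta W$. Where $z^*$ is descending, $W_t\geq(\frac{12}5-1)\eta W\geq\eta W$. Hence
$$\int W_t\,n\geq\eta N-6\eta N_+ .$$
The weight varies by a bounded factor on each cell, and $W\leq1$. So \eqref{weak} and the hypothesis give
\begin{equation}\label{source}
\int W\sigma^2\ll\kappa^2N+\kappa T .
\end{equation}
The right-hand side of \eqref{morawetz} is therefore at most
$$5\eta T+O\big((\eta+\kappa^{1/2})\sqrt{NT}+\kappa N\big)\leq T+O(\delta\eta N),$$
where we used $\eta^2\leq\kappa=\delta\eta$. We conclude that
$$\eta N+T\leq6\eta N_++O(\delta\eta N).$$
For small $\delta$ this gives $N\leq12N_+$ and $T\leq6\eta N$. Then \eqref{source} gives $\int W\sigma^2\ll\eta^2N$, and the lemma follows.
\end{proof}

\subsection{Approximation by standing waves}
Let $K\geq3$ be a constant depending only on $\Gamma$, to be fixed in Section 5. Put
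$$R=\{|x|\leq K,\ h/K\leq y\leq Kh\},\qquad\cD(g)=\min_{A\in\CC}\int_R|q_g-A\e^{\i kt}|^2 .$$
The horizontal sides of $R$ have hyperbolic length about $1/h$. The next lemma says that on average $u$ is close to a single standing wave along this whole length.

\begin{lem}\label{coherent}
We have $\displaystyle\int W_0(g(\i))\,\cD(g)\,dg\ll L\int Wm$.
\end{lem}

\begin{proof}
Let $J$ be the range of $t$ in $R$, an interval of bounded length. Put
$$\Omega=\{|x|\leq2h^{-4},\ h/K\leq y\leq h^{-2}\}.$$
This set lies within distance $O(L)$ of $\i$, and $\int_\Omega1\ll h^{-4}L$. In the first two steps we fix $g$ and omit it from the notation.

\smallskip
\emph{Step 1.} We claim that for $|b|\leq2K$
\begin{equation}\label{shift}
\int_J\int_{|x|\leq\frac23h^{-4}}|q(x+b,t)-q(x,t)|^2\,dx\,dt\ll\int_\Omega m .
\end{equation}
Let $v=\chi_1(h^4x)w$, where $0\leq\chi_1\leq1$ is smooth, equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Then $v$ satisfies \eqref{ode} with a new source $\varsigma$. On $\Omega$ we have $yh^4\leq h^2\leq\eta$, and so
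$$|\varsigma|\leq|\sigma|+O\big(\eta\sqrt{n+\tau}\big),\qquad y|v_x|\leq\sqrt\tau+O(\eta\sqrt n).$$
Take the Fourier transform in $x$, with dual variable $\xi$, and put
$$\hat n=|\hat v_t|^2+k^2|\hat v|^2,\qquad\hat m=y^2\xi^2|\hat v|^2+\eta\hat n+\eta^{-1}|\hat\varsigma|^2 .$$
Let $J'$ be the range of $t$ in $\Omega$. By Plancherel's theorem,
\begin{equation}\label{planch}
\int_{J'}\int_\RR\hat m\,d\xi\,dt\ll\int_\Omega m .
\end{equation}

Fix $\xi$ with $|\xi|\geq h$. We have $\hat v_{tt}+(k^2-y^2\xi^2)\hat v=-\hat\varsigma$. So the energy $\cE=\hat n-y^2\xi^2|\hat v|^2$ satisfies
$$\partial_t\cE=2y^2\xi^2|\hat v|^2-2\Re(\hat\varsigma\,\overline{\hat v_t})\leq2\hat m .$$
Let $\vartheta(t)\geq0$ be a translate of a fixed bump function of integral one, supported where $\e^{-1}h^{-2}\leq y\leq h^{-2}$. On its support $y|\xi|\geq1+k$. Therefore
\begin{align*}
\int\vartheta\,\cE\,dt&\leq\int\vartheta|\hat v_t|^2dt\\
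&=\int\Big(\big(\tfrac12\vartheta''+\vartheta(k^2-y^2\xi^2)\big)|\hat v|^2+\vartheta\Re(\hat\varsigma\,\overline{\hat v})\Big)dt\ll\int_{J'}\hat m\,dt .
\end{align*}
The interval $J$ lies to the right of the support of $\vartheta$. It follows that $\cE(t)\leq O(\int_{J'}\hat m\,dt)$ for $t\in J$, and hence that
$$\int_J\hat n\,dt\ll\int_{J'}\hat m\,dt\qquad(|\xi|\geq h).$$
For $|\xi|<h$ we have instead $|\e^{\i b\xi}-1|^2\hat n\ll h^2\hat n\leq\hat m$. The Fourier transform of $\chi_1(h^4x)q$ has squared modulus at most $2\hat n$. So these two bounds, Plancherel's theorem and \eqref{planch} give \eqref{shift}.

\smallskip
\emph{Step 2.} Put
$$\cD_1(g)=\int_J\int_{-K}^K\int_{-K}^K|q(x,t)-q(x',t)|^2\,dx\,dx'\,dt .$$
Let $\bar q(t)=\int q(x,t)\vartheta_1(x)\,dx$, where $\vartheta_1\geq0$ is a fixed bump function of integral one on $[-1,1]$. Then $\int_R|q-\bar q|^2\ll\cD_1(g)$. By \eqref{ode} we have $q_t-\i kq=-y^2w_{xx}-\sigma$, so
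$$\frac{d}{dt}\big(\e^{-\i kt}\bar q\big)=\e^{-\i kt}\int(y^2w_x\vartheta_1'-\sigma\vartheta_1)\,dx .$$
The square of the oscillation of $\e^{-\i kt}\bar q$ over $J$ is thus $O(\int_Rm)$. Hence
\begin{equation}\label{D1}
\cD(g)\ll\cD_1(g)+\int_Rm_g .
\end{equation}

\smallskip
\emph{Step 3.} Let $g_b(z)=g(z+b)$. By \eqref{shift},
$$\int_{|b|\leq\frac12h^{-4}}\cD_1(g_b)\,db\ll\int_\Omega m_g .$$
The map $g\mapsto g_b$ preserves $dg$, and $W_0(g_b(\i))\asymp W_0(g(\i))$ by \eqref{slow}. We integrate against $W_0(g(\i))\,dg$ and use \eqref{fubini} to get
$$h^{-4}\int W_0(g(\i))\,\cD_1(g)\,dg\ll h^{-4}L\int Wm .$$
Together with \eqref{D1} and \eqref{fubini} this proves the lemma.
\end{proof}

\section{Bounding the flux}

So far we have not used the periodicity of $V$. We will need one element of $\Gamma$ which is of bounded size and is definitely non-affine, when seen from a given point.

\begin{lem}\label{group}
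There is $K_0=K_0(\Gamma)$ with the following property. If $g(\i)$ lies within distance $1$ of a point which is not descending, then $g^{-1}\Gamma g$ contains an element $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with all entries at most $K_0$ in absolute value and with $c\geq1/K_0$.
\end{lem}

\begin{proof}
Conjugation by a bounded affine map changes $c$ by a bounded factor. So we may assume that $g(\i)$ itself is not descending.

Suppose that $D(g(\i))=0$. Then $g^{-1}\Gamma g=g_0^{-1}\Gamma g_0$, with $g_0$ in a fixed compact subset of $\PSL(2,\RR)$. No point of the boundary is fixed by all of $\Gamma$. So for each $g_0$ there is $\gamma\in\Gamma$ such that $g_0^{-1}\gamma g_0$ has non-zero lower left entry. The claim follows by continuity and compactness.

Otherwise $\i$ lies in a horoball of $g^{-1}\Gamma g$ based at a point $p$ with $|p|<2$. The stabiliser of $p$ is generated by a matrix
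$$\begin{pmatrix}1+cp&-cp^2\\c&1-cp\end{pmatrix},\qquad c>0,$$
and $\hgt_p(z)=y/(c|z-p|^2)$. Since $\hgt_p(\i)>1$, we have $c<1$. Taking powers replaces $c$ by its multiples, and one of these lies in $[1,2]$.
\end{proof}

We call $g$ \emph{admissible} if it satisfies the hypothesis of Lemma \ref{group}. We now fix $K=20K_0^2$, where we may assume $K_0\geq1$, and put
$$U=\{|x|\leq K,\ 0<y\leq Kh\}.$$

\begin{lem}\label{flux}
If $g$ is admissible, then
$$\int_Rn_g\ll\cD(g)+\delta\int_U\frac yh\,(n_g+\tau_g)+k\|F\|_{gU}\|u\|_{gU}.$$
\end{lem}

\begin{proof}
After conjugating $\Gamma$ and $V$ by $g$, we may assume that $g$ is the identity. Let $\gamma$ be the element given by Lemma \ref{group}, and put $\tilde u=u\circ\gamma$. A tilde will indicate a quantity formed from $\tilde u$. Since $V$ commutes with $\gamma$, we have $\tilde F=F\circ\gamma$. Write $\cD=\cD(g)$, let $A$ attain the minimum in its definition, and put
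$$\mathcal R=\int_U\frac yh\,(n+\tau).$$

\smallskip
\emph{The translated wave.} Let $j=cz+d$ and $j_0=cx+d$, and consider
$$U_0=\{\tfrac12\leq j_0\leq3,\ y\leq\e h\},\qquad R_0=\{1\leq j_0\leq2,\ h/\e\leq y\leq h\}.$$
On $U_0$ we have $\frac12\leq|j|\leq4$. Since $\gamma z=a/c-1/(cj)$ and $\Im\gamma z=y/|j|^2$, the sets $U_0$ and $\gamma U_0$ lie in $U$, and the sets $R_0$ and $\gamma R_0$ lie in $R$. Also $\gamma$ distorts $dx\,dt$ by a bounded factor on $U_0$.

Now $q=y^{-1/2}(-y\partial_y+\frac12+\i k)u$, and the differential of $\gamma$ turns the unit vector $y\partial_y$ through the angle $-2\arg j=O(y)$. Hence on $U_0$
$$\tilde q=|j|^{-1}q\circ\gamma+O\big(y\sqrt{n+\tau}\circ\gamma\big),\qquad\tilde n+\tilde\tau\ll(n+\tau)\circ\gamma .$$
Moreover $t(\gamma z)=t+2\log|j|$. On $R_0$ we have $|j|=j_0+O(h^2)$, and $(1+k)h^2\leq\delta$. Therefore
\begin{equation}\label{translate}
\int_{R_0}\big|\tilde q-j_0^{-1}A\e^{\i k(t+2\log j_0)}\big|^2\ll\cD+\delta^2|A|^2+\delta^2\mathcal R .
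\end{equation}

\smallskip
\emph{The flux identity.} We have $\Im(q\overline{\tilde q})=k(w\tilde w_t-w_t\tilde w)$. By \eqref{ode},
$$\partial_t(w\tilde w_t-w_t\tilde w)+\partial_x\big(y^2(w\tilde w_x-w_x\tilde w)\big)=\sigma\tilde w-w\tilde\sigma .$$
So for every bounded smooth real function $f$ with bounded gradient,
\begin{equation}\label{identity}
\int f_t\Im(q\overline{\tilde q})=-k\int f_xy^2(w\tilde w_x-w_x\tilde w)+k\int f(w\tilde\sigma-\sigma\tilde w).
\end{equation}
As before, this follows by density from the case of compactly supported functions. We choose
$$f=\chi_2(t-L)\,\chi_3(j_0)\sin(2k\log j_0).$$
Here $\chi_2$ increases smoothly from $0$ on $(-\infty,0]$ to $1$ on $[1,\infty)$, and $\chi_3\geq0$ is a fixed non-zero bump function supported in $(1,2)$. Then $f_t$ is supported in $R_0$, and every cell which meets the support of $f$ lies in $U_0$. Since $1+k=\delta/h$,
\begin{equation}\label{gradf}
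y|f_x|\ll\delta y/h,\qquad|\nabla f|\ll y/h .
\end{equation}

\smallskip
\emph{The left-hand side of \eqref{identity}.} If we replace $q$ by $A\e^{\i kt}$ and $\tilde q$ by its approximation in \eqref{translate}, the left-hand side becomes
$$-\frac{|A|^2}{c}\int_1^2\chi_3(j_0)\sin^2(2k\log j_0)\,\frac{dj_0}{j_0}.$$
The last integral is a positive continuous function of $k$, with a positive limit as $k\to\infty$. So it is $\gg1$ for $k\geq k_0$. We estimate the error of the replacement by \eqref{translate} and the Cauchy--Schwarz inequality. For small $\delta$ we find
\begin{equation}\label{lower}
|A|^2\ll\Big|\int f_t\Im(q\overline{\tilde q})\Big|+\cD+\delta\mathcal R .
\end{equation}

\smallskip
\emph{The right-hand side of \eqref{identity}.} By \eqref{gradf} the first term is
$$\ll\delta\int_{U_0}\frac yh\big(\sqrt{n\tilde\tau}+\sqrt{\tau\tilde n}\big)\ll\delta\mathcal R .$$
The second term equals
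$$k\int f(u\tilde F-F\tilde u)\,d\mu+k\int f(\tilde u\,Vu-u\,V\tilde u)\,d\mu .$$
Its first part is $O(k\|F\|_U\|u\|_U)$. In its second part, $V$ is self-adjoint on each cell $Q$, so we may subtract a constant from $f$ on $Q$. By $\|V\|\leq\delta k$ and \eqref{gradf}, this part is
$$\ll\delta k^2\sum_{Q\subset U_0}\Big(\inf_Q\frac yh\Big)\|u\|_Q\|\tilde u\|_Q\ll\delta\mathcal R .$$
We insert these bounds in \eqref{lower}. Since $\int_Rn\ll|A|^2+\cD$, the lemma follows.
\end{proof}

Averaging over $g$ gives our main estimate.

\begin{prop}\label{key}
For every $k_0>0$ there are $\delta$ and $C$, depending only on $\Gamma$ and $k_0$, with the following property. If $k\geq k_0$ and $V$ is $(\delta,k)$-weak, then every real $u\in H^2$ satisfies
\begin{equation}\label{keyest}
k^2\|\rho^{1/2}u\|^2\leq C\big(kL\|F\|\|u\|+L^2\|F\|^2\big),\qquad F=(-\Delta+V-E)u .
\end{equation}
\end{prop}

\begin{proof}
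The left-hand side is $O(N)$. If $\|F\|^2>\kappa^2N$, then $N\leq\delta^{-4}L^2\|F\|^2$, which is acceptable. So we may assume that Lemma \ref{energy} applies.

Suppose that $z^*$ is not descending. Then every $g$ with $\dist(g(\i),z^*)\leq1$ is admissible and satisfies $z\in gR$ and $W(z)\ll W_0(g(\i))$. The set of these $g$ has a fixed positive measure. Hence
$$N\leq12N_+\ll\int_{g\text{ admissible}}W_0(g(\i))\Big(\int_Rn_g\Big)dg .$$
We apply Lemma \ref{flux} and consider its three terms in turn.

By Lemmas \ref{energy} and \ref{coherent}, the first term contributes $O(L\eta N)=O(\delta N)$.

For $z\in U$ we have $W_0(g(\i))\ll(h/y)^{5\eta}W(gz)$, and $5\eta\leq\frac12$. Since $\int_U(y/h)^{1/2}\ll1$, Fubini's theorem shows that the second term contributes $O(\delta(N+T))=O(\delta N)$.

For the third term, fix $z$ and $\ell$. Then $z\in gU$ only if $x_0$ lies in an interval of length $2K\ell$. Consequently
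$$\int_{\{g:\,z\in gU\}}W_0(g(\i))\,dg\leq2K\int_\RR\e^{-\eta|t-t_1|}dt\ll\eta^{-1}.$$
By the Cauchy--Schwarz inequality, the third term contributes $O(k\eta^{-1}\|F\|\|u\|)$.

Altogether $N\ll\delta N+k\eta^{-1}\|F\|\|u\|$, where the implied constant does not depend on $\delta$. As $N$ is finite, the proposition follows on fixing $\delta$ small enough.
\end{proof}

\section{Absolute continuity and absence of gaps}

\subsection{Proof of Theorem \ref{smooth}}
Fix $k_0>0$ and take $\delta$ from Proposition \ref{key}.

The potential of $H_V$ is $(\delta,k)$-weak whenever
$$\|V\|_\infty\leq\kappa k=\frac{\delta^2k}{\log((1+k)/\delta)} .$$
Taking $k_0=1$, we see that this holds for all $k\geq C_\Gamma'M\log M$, where $M=2+\|V\|_\infty$. For any given $k_0$, it holds for all $k\geq k_0$ if $\|V\|_\infty$ is small enough. For these $k$ we have \eqref{keyest} with $F=(H_V-E)u$.

For $H_\beta$ and $k\geq k_1$, we apply Proposition \ref{key} to the function $v$ of Lemma \ref{effective}. By \eqref{compare},
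$$\|v\|\leq2\|u\|+2k^{-1}\|F\|,\qquad\|\rho^{1/2}u\|\ll\|\rho^{1/2}v\|+k^{-1}\|F\| .$$
So \eqref{keyest} holds with $F=(H_\beta-E)u$ and a larger constant.

This determines $E_0$, with the properties stated in Theorem \ref{main}. Since $H$ is a real operator, the estimate extends to complex $u$ in its domain.

Now let $u=\one_I(H)\psi$ and $E\in I$. Then $\|u\|\leq\|\psi\|$ and $\|F\|\leq|I|\|\psi\|$. As $|I|\leq1$ and $L\ll\log(2+k)\ll k$, we obtain
$$\|\rho^{1/2}\one_I(H)\psi\|^2\ll\frac{\log(2+k)}{k}\,|I|\,\|\psi\|^2 .$$
None of the constants depends on $t_1$. \qed

\subsection{Proof of Theorem \ref{main}}
(i) Taking adjoints in Theorem \ref{smooth}, we get
$$\|\one_I(H)\rho^{1/2}\psi\|^2\ll|I|\,\|\psi\|^2 .$$
So the spectral measure of $\rho^{1/2}\psi$ has a bounded density on $(E_0,\infty)$. Since $\rho>0$, the vectors $\rho^{1/2}\psi$ are dense, and (i) follows.

\smallskip
(ii) Suppose first that $X$ has cusps. The horoballs contain arbitrarily large balls which are free of scatterers, or on which $V$ is arbitrarily small. Moving compactly supported Weyl sequences of $-\Delta$ into these balls shows that $[\frac14,\infty)\subset\spec H$.

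Now let $X$ be compact, so that $D=0$. Summing Theorem \ref{smooth} over $O(\ell)$ values of $t_1$, we find that
\begin{equation}\label{strip}
\|\one_{\{|t-s|\leq\ell+1\}}\,\one_I(H)\|^2\ll\ell\,|I|,\qquad s\in\RR,\quad\ell\geq1 ,
\end{equation}
for intervals $I$ as in that theorem. We show that \eqref{strip} cannot hold at the edge of a gap.

Suppose that (ii) is false. Since $H$ is unbounded above, there are $E_*\in\spec H$ and $E_1$ with $E_0<E_1<E_*$, such that $[E_1,E_*)$ does not meet the spectrum. Put $Z=(H-E_1)^{-1}$. Then
$$\lambda_*=\max\spec Z=(E_*-E_1)^{-1}.$$

For $H_V$ put $t'=t$. For $H_\beta$ put
$$t'=t+\sum_{p\in\cP}\chi(\dist(\cdot,p))\,(t(p)-t),$$
which is constant near each scatterer. In both cases $|t'-t|\leq1$, and $\nabla t'$ and $\Delta t'$ are bounded. Multiplication by $\e^{\i\theta t'}$ preserves the domain of $H$, and
$$\e^{\i\theta t'}H\e^{-\i\theta t'}=H+\i\theta(2\nabla t'\cdot\nabla+\Delta t')+\theta^2|\nabla t'|^2 .$$
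The coefficients of $\theta$ and $\theta^2$ are $H$-bounded. Hence $Z_\theta=\e^{\i\theta t'}Z\e^{-\i\theta t'}$ is analytic in norm near $\theta=0$. Since $\|Z_\theta\|=\|Z\|$, it follows that
$$\|Z_\theta+Z_{-\theta}-2Z\|\ll\theta^2,\qquad\theta\in\RR .$$

Let $\omega$ be smooth and real, supported in $[-1,1]$, with $\int\omega^2=1$. Let $\omega_s$ denote multiplication by $\ell^{-1/2}\omega((t'-s)/\ell)$. Then $\int\omega_s^2\,ds=1$, and by Plancherel's theorem
$$\int_\RR\omega_sZ\omega_s\,ds=\frac{\ell}{2\pi}\int_\RR|\hat\omega(\ell\theta)|^2Z_\theta\,d\theta=Z+O(\ell^{-2}).$$
The last step holds because $\frac\ell{2\pi}|\hat\omega(\ell\theta)|^2$ is an even probability density with variance $O(\ell^{-2})$.

Choose a unit vector $\psi$ with $\langle(\lambda_*-Z)\psi,\psi\rangle\leq\ell^{-2}$. Then
$$\int\langle(\lambda_*-Z)\omega_s\psi,\omega_s\psi\rangle\,ds\ll\ell^{-2},\qquad\int\|\omega_s\psi\|^2ds=1 .$$
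So for some $s$ there is a unit vector $\psi'$, supported in $\{|t-s|\leq\ell+1\}$, such that
$$\langle(\lambda_*-Z)\psi',\psi'\rangle\ll\ell^{-2}.$$

Let $I=[E_*,E_*+\epsilon]$ with $\epsilon\leq1$. We have $\lambda_*-Z\geq0$, and $\lambda_*-Z\gg\epsilon$ on the range of $1-\one_I(H)$. Taking $\epsilon=C_1\ell^{-2}$ with a large constant $C_1$, we conclude that $\|\one_I(H)\psi'\|^2\geq\frac12$. On the other hand, \eqref{strip} gives $\|\one_I(H)\psi'\|^2\ll C_1\ell^{-1}$. This is a contradiction for large $\ell$. \qed

\end{document}
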